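\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Area}{Area}

\begin{document}
\title[Spectral curves of CMC surfaces of genus two]{Spectral curves of constant mean curvature surfaces of genus two, with applications to minimal surfaces in $S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the hyperelliptic involution is a hidden symmetry of every closed constant mean curvature surface of genus two in $S^3$ or $\R^3$: it is realized by finitely many Bianchi--B\"acklund transformations through closed surfaces. This attaches a compact spectral curve to each such surface, without any assumption of symmetry or embeddedness. The curve is the only obstruction to transforming the surface into one which is invariant under a half-turn inducing the involution. We also prove that minimal surfaces of genus at least two immersed in $S^3$ by first eigenfunctions admit no such transformation.
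\end{abstract}
\maketitle

{\bf Keywords:} CMC surfaces; loop groups; spectral curves; Lawson surfaces

{\bf MSC(2020):} 53A10, 53C42, 53C43

\section{Introduction}

Loop group methods describe a surface best when some symmetry produces an object which is polynomial in the loop parameter $\lambda$. A one-parameter group of symmetries yields the Delaunay potentials of Burstall--Kilian \cite{BK}, from which Dorfmeister and Wang \cite{DW} construct Willmore Moebius strips. For constant mean curvature (CMC) tori no symmetry has to be assumed. The commutativity of the fundamental group already yields polynomial Killing fields and a compact spectral curve \cite{Bo,Hi,PS}.

In higher genus this mechanism breaks down, since the flat connections associated with the surface are irreducible for generic $\lambda$ \cite{He1}. The spectral curves of S.~Heller \cite{He2} and the Fuchsian potentials of Heller--Heller--Traizet \cite{HHT} concern surfaces on which a large group of symmetries has been imposed. The main open questions, however, are about surfaces without given symmetries. Lawson's surface $\xi_{2,1}$ \cite{La} is expected to be the only embedded minimal surface of genus two in $S^3$, and Kusner \cite{Ku} conjectured that it minimizes the Willmore energy in its genus. The Willmore problem has been solved in genus one \cite{MN,NW} and in large genus \cite{HH}, but not in genus two.

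Every Riemann surface $M$ of genus two carries the hyperelliptic involution $\sigma$. There is no evident reason for an immersion of $M$ to respect $\sigma$. We show that a CMC immersion always does so on the level of the loop group. The notions used in the statement are recalled in Section 2.

\begin{theorem}\label{main}
Let $M$ be a compact Riemann surface of genus two and $f$ a conformal CMC immersion of $M$ into $S^3$ or $\R^3$, with associated family of flat connections $\nabla^\lambda$. Then there is a gauge $\xi(\lambda)=\xi_0+\dots+\lambda^p\xi_p$, unique up to sign, which does not vanish for any $\lambda\in\C$ and satisfies
\begin{equation}\label{eq-main}
\xi\circ\nabla^\lambda=\sigma^*\nabla^\lambda\circ\xi,\qquad
a(\lambda):=\det\xi(\lambda)=\prod_{j=1}^p(\lambda-\alpha_j)(1-\bar\alpha_j\lambda)
\end{equation}
with $0<|\alpha_j|<1$. Moreover:
\begin{enumerate}
\item Up to congruence, $f\circ\sigma$ is obtained from $f$ by $p$ B\"acklund transformations, and not by fewer. All intermediate surfaces are conformal CMC immersions of $M$ with the area and the mean curvature of $f$.
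\item $p=0$ if and only if $f\circ\sigma=R\circ f$ for a rotation $R$ by $\pi$ about a geodesic. In particular, this holds whenever $\nabla^\lambda$ is irreducible for $0<|\lambda|<1$.
\item The set of roots of odd multiplicity of $a$ is invariant under B\"acklund transformations. It is empty if and only if finitely many such transformations carry $f$ to a surface as in $(2)$. If it has $2k$ elements, then one obtains from $f$ at least $2^k$ pairwise non-congruent immersions of $M$.
\end{enumerate}
\end{theorem}

We call $\eta^2=a(\lambda)$ the \emph{spectral curve} of $f$, and $p$ its \emph{spectral degree}. We also show that $p$ can change in a family of surfaces in $S^3$ only under an explicit degeneracy (Theorem \ref{thm-def}). Finally, for minimal surfaces of any genus $g\geq2$ which are immersed by first eigenfunctions, we prove that $\nabla^\lambda$ is irreducible off the unit circle (Theorem \ref{thm-first}).

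Two ingredients are known. Irreducible flat $SL(2,\C)$-connections in genus two are invariant under $\sigma$ up to gauge, see Goldman \cite{Go} and Heu--Loray \cite{HL}. And the idea of comparing gauge equivalent families by simple factor dressing was used by Heller \cite{He2} for Lawson symmetric surfaces, which is the work closest to ours. We include proofs of both in the form needed here.

We do not settle the two conjectures mentioned above. In particular, we do not prove that embedded surfaces have $p=0$, nor do we construct surfaces with $p>0$.

This paper is organized as follows. Section 2 recalls the loop group formalism and the B\"acklund transformation. Section 3 treats gauges between two families in arbitrary genus $g\geq2$. Theorem \ref{main} is proved in Section 4. Deformations are discussed in Section 5, and minimal surfaces in Section 6.

\section{CMC surfaces and their loop group formalism}

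\subsection{Basic definitions}

\emph{Throughout, $M$ is a compact connected Riemann surface of genus $g\geq2$ with canonical bundle $K$, and $V\to M$ is a rank two bundle with structure group $SU(2)$. Two immersions of $M$ are called congruent if they differ, as maps, by an orientation preserving isometry of the target.}

\begin{definition}
A {\bf CMC family} on $V$ is a family of flat connections
\[
\nabla^\lambda=\nabla+\lambda^{-1}\Phi-\lambda\Phi^*,\qquad\lambda\in\C^*,
\]
where $\nabla$ is an $SU(2)$-connection and $\Phi$ is a nowhere vanishing nilpotent $(1,0)$-form with values in $\mathrm{End}(V)$. Two families are {\bf isomorphic} if they differ by an $SU(2)$-gauge which is independent of $\lambda$.
\end{definition}

If $\nabla^{\lambda_j}$ is trivial for some $\lambda_j\in S^1$, we choose a parallel $SU(2)$-frame $F_j$ and consider the closed $\mathfrak{su}(2)$-valued one-form
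\[
\omega_j=F_j^{-1}\Big(\frac{\dd}{\dd t}\Big|_{t=0}\nabla^{\lambda_je^{it}}\Big)F_j .
\]
We use the following standard correspondence \cite{Bo,He2,Hi}.
\begin{enumerate}
\item The conformal CMC immersions $M\to S^3=SU(2)$ are the maps $f=F_2^{-1}F_1$ given by CMC families which are trivial at two points $\lambda_1\neq\lambda_2$ of $S^1$. These \emph{Sym points} determine the mean curvature, and $(\lambda_1,\lambda_2)=(1,-1)$ gives the minimal surfaces.
\item Up to scaling, the conformal CMC immersions $M\to\R^3=\mathfrak{su}(2)$ are given by $\dd f=\omega_1$, where $\nabla^{\lambda_1}$ is trivial and $\omega_1$ is exact.
\end{enumerate}
For fixed Sym points, the induced metric is a fixed multiple of $\tr(\Phi\Phi^*)$, and two immersions are congruent if and only if their families are isomorphic.

Flatness implies that $\Phi$ is holomorphic for $\bar\partial=\nabla^{0,1}$. So $S=\ker\Phi$ is a holomorphic line bundle and $\Phi$ induces an isomorphism $V/S\to K\otimes S$. Hence
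\begin{equation}\label{eq-deg}
\deg S=1-g,\qquad\deg V/S=g-1 .
\end{equation}

For a homomorphism $\xi:V\to\tilde V$ let $\adj\xi:\tilde V\to V$ be its adjugate, so that $\adj\xi\cdot\xi=\det\xi$. Set $\xi^\dagger=(\adj\xi)^*$. This is a multiplicative antilinear involution, whose fixed points are the real multiples of special unitary maps. Since $\Phi^\dagger=-\Phi^*$, we have
\begin{equation}\label{eq-real}
(\nabla^\lambda)^\dagger=\nabla^{1/\bar\lambda}.
\end{equation}

\subsection{B\"acklund transformations}

We use the Bianchi--B\"acklund transformation in the form of simple factor dressing \cite{TU,BDLQ}. Let $0<|\alpha|<1$ and let $L\subset V$ be a $\nabla^\alpha$-parallel line subbundle, defined on all of $M$. With the orthogonal projections $\pi$ and $\pi^\perp$ onto $L$ and $L^\perp$, set
\begin{equation}\label{eq-h}
h(\lambda)=(\lambda-\alpha)\pi+(1-\bar\alpha\lambda)\pi^\perp .
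\end{equation}
Then $\lambda h(1/\bar\lambda)^\dagger=h(\lambda)$, and
\[
\det h=q_\alpha:=(\lambda-\alpha)(1-\bar\alpha\lambda).
\]

\begin{lemma}\label{lem-dress}
$\hat\nabla^\lambda=h\circ\nabla^\lambda\circ h^{-1}$ is a CMC family with $\hat\Phi=h(0)\Phi h(0)^{-1}$. If $\nabla^\lambda$ belongs to an immersion $f$ of $M$, then $\hat\nabla^\lambda$ belongs to an immersion $\hat f$ of $M$ with the same Sym points and the same area.
\end{lemma}

\begin{proof}
Conjugation by $h$ multiplies the block $\pi^\perp\nabla^\lambda\pi$ by $(1-\bar\alpha\lambda)/(\lambda-\alpha)$ and the block $\pi\nabla^\lambda\pi^\perp$ by the inverse factor. The first block vanishes at $\alpha$. By \eqref{eq-real} the second one vanishes at $1/\bar\alpha$. So $\hat\nabla^\lambda$ is rational in $\lambda$ with only simple poles at $0$ and $\infty$, and its residue at $0$ is $\hat\Phi$. On $S^1$ the gauge $u=h/\sqrt{q_\alpha}$ is special unitary, and hence so is $\hat\nabla^\lambda$. This gives the required form.

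Clearly $\hat\nabla^{\lambda_j}$ is trivial, with frame $\hat F_j=u(\lambda_j)F_j$. Writing $k_t=\hat F_j^{-1}u(\lambda_je^{it})F_j$, we have $k_0=I$ and $\hat\omega_j=\omega_j-\dd\dot k_0$. So the closing conditions are preserved.

Finally write $h=h(0)(I+\lambda b)$. Comparing the coefficients of $\lambda$ in the $(0,1)$-parts gives $\hat\Phi^*=h(0)(\Phi^*+\bar\partial b)h(0)^{-1}$. Since $\Phi$ is holomorphic, $\int_M\tr(\Phi\wedge\bar\partial b)=0$. Thus the two areas agree.
\end{proof}

We call $\hat f$ the \emph{B\"acklund transform} of $f$ along $L$.

\section{Polynomial gauges between CMC families}

Let $\nabla^\lambda$ and $\tilde\nabla^\lambda$ be CMC families on $V$ and $\tilde V$. For sections $\xi$ of $\Hom(V,\tilde V)$ and $\lambda\in\C$ we set
\begin{equation}\label{eq-D}
D_\lambda\xi=\big(\bar\partial\xi-\lambda(\tilde\Phi^*\xi-\xi\Phi^*)\big)+\big(\lambda\,\partial\xi+\tilde\Phi\xi-\xi\Phi\big),
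\end{equation}
where $\partial+\bar\partial$ is the connection induced by $\nabla$ and $\tilde\nabla$. Near $\lambda=\infty$ we use $\lambda^{-1}D_\lambda$ instead. For $\lambda\in\C^*$ the kernel $\mathcal K_\lambda$ of $D_\lambda$ consists of the parallel homomorphisms from $\nabla^\lambda$ to $\tilde\nabla^\lambda$. For every $\lambda$ the elements of $\mathcal K_\lambda$ have constant determinant on $M$.

The assumption $g\geq2$ enters through the next lemma.

\begin{lemma}\label{lem-zero}
Every nonzero $\xi\in\mathcal K_0$ is invertible. In particular $\dim\mathcal K_0\leq1$.
\end{lemma}

\begin{proof}
Suppose that $\xi\neq0$ and $\det\xi=0$. Since $\xi$ is holomorphic, it has rank one outside a finite set. There its kernel is $\Phi$-invariant and its image is $\tilde\Phi$-invariant, so they equal $S$ and $\tilde S$. We obtain a nonzero holomorphic map $V/S\to\tilde S$, contradicting \eqref{eq-deg}. The last claim holds because a quadratic form on a complex space of dimension two has a nontrivial zero.
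\end{proof}

By a \emph{polynomial gauge} we mean a polynomial $\zeta(\lambda)\not\equiv0$ with $\zeta(\lambda)\in\mathcal K_\lambda$ for all $\lambda\in\C$.

\begin{proposition}\label{prop-poly}
Assume that $\mathcal K_\lambda\neq0$ for uncountably many $\lambda$. Then there is a polynomial gauge $\xi$, of some degree $p$, such that
\begin{enumerate}
\item $\xi(\lambda)\neq0$ for all $\lambda\in\C$, and $\xi(\lambda)$ spans $\mathcal K_\lambda$ for all but finitely many $\lambda$;
\item every polynomial gauge is the product of $\xi$ and a scalar polynomial;
\item $\lambda^p\xi(1/\bar\lambda)^\dagger=\xi(\lambda)$ and $\det\xi=q_{\alpha_1}\cdots q_{\alpha_p}$ with $0<|\alpha_j|<1$.
\end{enumerate}
It is unique up to sign and will be called the {\bf primitive gauge}.
\end{proposition}

\begin{proof}
Consider $D_\lambda$ as an operator $W^{1,2}\to L^2$. For each $\lambda\in\C P^1$ at least one of the two type components in \eqref{eq-D} is elliptic. So $D_\lambda$ has closed range and a finite dimensional kernel consisting of smooth sections.

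Fix $\lambda_0$ and let $\Pi$ be the orthogonal projection onto the range of $D_{\lambda_0}$. For $\lambda$ near $\lambda_0$ the operator $\Pi D_\lambda$ maps $\mathcal K_{\lambda_0}^\perp$ isomorphically onto this range. Hence its kernel is the graph of a map $G(\lambda):\mathcal K_{\lambda_0}\to\mathcal K_{\lambda_0}^\perp$, which is holomorphic in $\lambda$ and vanishes at $\lambda_0$. This identifies $\mathcal K_\lambda$ with the kernel of
\begin{equation}\label{eq-A}
A(\lambda)=(I-\Pi)D_\lambda(I+G(\lambda)):\mathcal K_{\lambda_0}\to L^2 .
\end{equation}
Here $A$ is holomorphic and has a finite dimensional domain. As $\C P^1$ is compact and connected, $\dim\mathcal K_\lambda$ takes its minimal value outside a finite set. By the assumption and Lemma \ref{lem-zero} this value is one.

By Cramer's rule the kernel of $A$ depends meromorphically on $\lambda$. Clearing denominators and common zeros, we see that the lines $\mathcal K_\lambda$ extend across the finite set to a holomorphic line subbundle $\mathcal L$ of $\C P^1\times W^{1,2}$, with $\mathcal L_\lambda\subset\mathcal K_\lambda$. Its dual has nonzero sections, so $\mathcal L\cong\mathcal O(-p)$ with $p\geq0$. Let $\xi$ be a section without zeros on $\C$ and with a pole of order $p$ at $\infty$. By Liouville's theorem $\xi$ is a polynomial of degree $p$. This proves (1) and (2).

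By \eqref{eq-real}, $\lambda^p\xi(1/\bar\lambda)^\dagger$ is a polynomial gauge of degree $p$, hence equal to $c\,\xi$ for a constant $c$. As the operation is an antilinear involution, $|c|=1$, and after rescaling $\xi$ we have $c=1$. For $\lambda=e^{it}$ the nonzero parallel section $e^{-ipt/2}\xi(\lambda)$ is then fixed by $\dagger$, whence $\lambda^{-p}\det\xi>0$ on $S^1$. Moreover $\det\xi(0)\neq0$ by Lemma \ref{lem-zero}. So $\det\xi$ has degree $2p$, its roots are symmetric with respect to $S^1$, and none of them lies on $S^1$. Since $\lambda^{-1}q_\alpha>0$ on $S^1$, a positive rescaling gives (3). This normalization leaves only a sign.
\end{proof}

\begin{proposition}\label{prop-fact}
For any ordering of $\alpha_1,\dots,\alpha_p$ the primitive gauge factors as $\xi=u\,h_p\cdots h_1$. Here $h_1,\dots,h_p$ define successive B\"acklund transformations with $\det h_j=q_{\alpha_j}$, and $u$ is an isomorphism of CMC families.
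\end{proposition}

\begin{proof}
For $p=0$ the gauge is special unitary by Proposition \ref{prop-poly}\,(3). Let $p>0$ and $\alpha=\alpha_1$. The parallel section $\xi(\alpha)$ has rank one everywhere, so its kernel $L$ is a $\nabla^\alpha$-parallel line bundle. By the reality condition, $\ker\xi(1/\bar\alpha)=L^\perp$. With $h$ as in \eqref{eq-h},
\begin{equation}\label{eq-div}
\xi':=\xi h^{-1}=\frac{\xi\pi}{\lambda-\alpha}+\frac{\xi\pi^\perp}{1-\bar\alpha\lambda}
\end{equation}
is therefore a polynomial gauge of degree $p-1$ from $\hat\nabla^\lambda$ to $\tilde\nabla^\lambda$. It has no zeros, it satisfies the reality condition, and $\det\xi'=q_{\alpha_2}\cdots q_{\alpha_p}$. So it is primitive, and we conclude by induction.
\end{proof}

\section{The spectral curve in genus two}

From now on until the end of Section 5 we assume $g=2$. Let $w_1,\dots,w_6$ be the fixed points of $\sigma$.

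\subsection{Flat connections and the hyperelliptic involution}

We need the invariance mentioned in the introduction for all flat connections, together with a sign. It follows from a count of Euler characteristics of the kind used for rigid local systems \cite{Ka}.

\begin{lemma}\label{lem-index}
For every flat $SL(2,\C)$-connection on $V$ there is a nonzero parallel homomorphism $\xi:V\to\sigma^*V$ with $\sigma^*\xi=-\adj\xi$.
\end{lemma}

\begin{proof}
Consider the flat bundle $E=V\otimes\sigma^*V$ with fibres $E_x=V_x\otimes V_{\sigma(x)}$. The map $\tau(v\otimes v')=v'\otimes v$ is a parallel involution of $E$ covering $\sigma$. On $E_{w_i}$ its fixed space has dimension three.

Triangulate $M/\sigma=S^2$ with the six branch points among the vertices, lift the triangulation to $M$, and consider the $\tau$-invariant cochains with coefficients in $E$. Each cell of $S^2$ contributes four dimensions, except for the six branch points, which contribute three. So the invariant parts $H^i_+$ of $H^i(M,E)$ satisfy
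\[
\dim H^0_+-\dim H^1_+ +\dim H^2_+=4\chi(S^2)-6=2 .
\]
The form $\det\otimes\det$ on $E$ is parallel, nondegenerate and $\tau$-invariant, and $\sigma$ preserves the orientation. By Poincar\'e duality $\dim H^2_+=\dim H^0_+$. Therefore $H^0_+\neq0$.

Now identify $v\otimes v'$ with the homomorphism $\det(v,\cdot)\,v'$. Its adjugate is $-\det(v',\cdot)\,v$. Thus invariance under $\tau$ means $\sigma^*\xi=-\adj\xi$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Since $\sigma$ is holomorphic, $\sigma^*\nabla^\lambda$ is a CMC family, namely that of $f\circ\sigma$. By Lemma \ref{lem-index} we can apply Proposition \ref{prop-poly} to $\nabla^\lambda$ and $\sigma^*\nabla^\lambda$. This gives the existence and uniqueness of $\xi$ in \eqref{eq-main}. For generic $\lambda$ the section $\xi(\lambda)$ is a multiple of the one in Lemma \ref{lem-index}. Hence for all $\lambda$
\begin{equation}\label{eq-inv}
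\sigma^*\xi=-\adj\xi,\qquad\sigma^*\xi\cdot\xi=-a(\lambda).
\end{equation}

(1). Proposition \ref{prop-fact} and Lemma \ref{lem-dress} provide a chain of $p$ transformations with the stated properties. A chain of length $m$ gives a polynomial gauge of degree $m$. This is a multiple of $\xi$, so $m\geq p$.

(2). By (1), $p=0$ if and only if $f\circ\sigma=R\circ f$ for an orientation preserving isometry $R$. Such an $R$ fixes $f(w_1)$ and acts as $-I$ on the tangent plane there. So it is the rotation by $\pi$ about the normal geodesic. If $p>0$, then $\nabla^{\alpha_1}$ is reducible.

(3). Let $\hat f$ be a B\"acklund transform of $f$, defined by $h$, and let $\hat\xi$ and $\hat a$ be its data. Then $\sigma^*h\cdot\xi\cdot\adj h$ is a polynomial gauge from $\hat\nabla^\lambda$ to $\sigma^*\hat\nabla^\lambda$. It equals $c(\lambda)\hat\xi$ for a polynomial $c$, and so $q_\alpha^2\,a=c^2\,\hat a$. This proves the invariance of the roots of odd multiplicity.

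Next we remove multiple roots. Let $\alpha$ be a multiple root of $a$ in the unit disk, put $L=\ker\xi(\alpha)$, and write $\xi=\xi'h$ as in \eqref{eq-div}. By \eqref{eq-inv} the image of $\xi(\alpha)$ is $\sigma^*L$. Since $\det\xi'(\alpha)=0$, the image of $\xi'(\alpha)$ is $\sigma^*L$ as well, and this is the kernel of $\sigma^*h(\alpha)$. Thus $\sigma^*h\cdot\xi'$ vanishes at $\alpha$, and by reality also at $1/\bar\alpha$. Consequently $q_\alpha^{-1}\,\sigma^*h\cdot\xi'$ is a polynomial gauge from $\hat\nabla^\lambda$ to $\sigma^*\hat\nabla^\lambda$ with determinant $a/q_\alpha^2$. So $\hat f$ has spectral degree at most $p-2$.

After finitely many such steps we reach a surface whose polynomial has simple roots, namely the $2k$ roots of odd multiplicity of $a$. For $k=0$ this surface is as in (2). For $k>0$ no transform of $f$ is, by the invariance just proved.

It remains to count, and we may assume that $a=q_{\alpha_1}\cdots q_{\alpha_k}$ has simple roots. For $I\subset\{1,\dots,k\}$ apply Proposition \ref{prop-fact} with the roots $\alpha_i$, $i\in I$, coming first. The first $|I|$ factors give an immersion $f_I$ and a polynomial gauge $\zeta_I$ from the family of $f$ to that of $f_I$, with $\det\zeta_I=\prod_{i\in I}q_{\alpha_i}$. If $f_I$ and $f_J$ are congruent, then the primitive gauge between them has determinant one, and $\zeta_J\adj\zeta_I$ is a polynomial multiple of it. So $\det\zeta_I\det\zeta_J$ is a square, which forces $I=J$. \qed

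\subsection{The monodromy over the spectral curve}

\begin{corollary}
At each $w_i$ the matrix polynomial $\xi(\lambda)|_{w_i}$ is trace free with determinant $a(\lambda)$. Moreover, on $\{(\lambda,\eta)\in\C^*\times\C^*\mid\eta^2=a(\lambda)\}$ there are holomorphic $SL(2,\C)$-valued maps $A_1,\dots,A_6$ with $A_i^2=-I$ such that the holonomy group of $\nabla^\lambda$ is generated by the products $A_iA_j^{-1}$.
\end{corollary}

\begin{proof}
The first claim is \eqref{eq-inv} evaluated at $w_i$. Choose a base point $x_0\neq w_i$. Let $c_i$ be paths from $x_0$ to $w_i$ which project to simple arcs in $S^2$ meeting only in their initial point. Let $P_i$ and $P_i'$ be the parallel transports of $\nabla^\lambda$ along $c_i$ and $\sigma c_i$, and set
\[
A_i=\eta^{-1}P_i^{-1}\,\xi|_{w_i}\,P_i=\eta^{-1}P_i^{-1}P_i'\,\xi|_{x_0}.
\]
Then $\det A_i=1$, $\tr A_i=0$ and $A_iA_j^{-1}=P_i^{-1}P_i'(P_j')^{-1}P_j$. The last expression is the holonomy along the lift of a loop around the $j$-th and then the $i$-th branch point. These lifts generate $\pi_1(M)$.
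\end{proof}

\begin{remark}\
\begin{enumerate}
\item Thus, over its spectral curve, every CMC surface of genus two has monodromy of the kind which one otherwise obtains by imposing the half-turn symmetry.
\item The roots $\alpha_j$ bound the failure of this symmetry. Indeed $\sigma^*\Phi=\xi(0)\Phi\xi(0)^{-1}$, and $h_j(0)$ has singular values $1$ and $|\alpha_j|$. So $\sigma$ is bi-Lipschitz for the induced metric with constant $|\alpha_1\cdots\alpha_p|^{-1}$.
\item For a hyperelliptic surface of genus $g$ the count in Lemma \ref{lem-index} gives $6-2g$. So the argument stops at genus two.
\end{enumerate}
\end{remark}

\section{Periods and deformations}

In this section the target is $S^3$. Let $\mathcal P_j\subset\mathfrak{su}(2)$ be the real span of the periods of $\omega_j$. We use the notation of Section 3 with $\tilde\nabla^\lambda=\sigma^*\nabla^\lambda$.

\begin{lemma}\label{lem-sym}
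Let $A$ be the map \eqref{eq-A} at $\lambda_0=\lambda_j$. In the frames $F_j$ and $\sigma^*F_j$, the kernel of $A'(\lambda_j)$ is the space of constant matrices which anticommute with $\mathcal P_j$. It contains $\xi(\lambda_j)$, and $\dim\mathcal P_j\leq2$. If $\dim\mathcal P_j=2$, then this kernel is one-dimensional.
\end{lemma}

\begin{proof}
In these frames $\mathcal K_{\lambda_j}$ is the space of all constant matrices $C$. For $\lambda=\lambda_je^{it}$ the connection on $\Hom(V,\sigma^*V)$ is
\[
\zeta\mapsto\dd\zeta+t(\sigma^*\omega_j\,\zeta-\zeta\omega_j)+O(t^2).
\]
So $A'(\lambda_j)C=0$ if and only if the closed form $\sigma^*\omega_j\,C-C\omega_j$ is exact. Since $\sigma$ acts as $-1$ on $H^1(M,\R)$, this means that $C$ anticommutes with $\mathcal P_j$.

Differentiating $D_\lambda\xi(\lambda)=0$ shows that $\xi(\lambda_j)$ has this property. By \eqref{eq-inv} and the reality condition, $\xi(\lambda_j)$ is a nonzero multiple of an element $C_j$ of $\mathfrak{su}(2)$. Hence $\mathcal P_j\perp C_j$. Finally, the matrices which anticommute with a plane in $\mathfrak{su}(2)$ are the multiples of its normal.
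\end{proof}

\begin{theorem}\label{thm-def}
Let $f_s$ be a smooth family of CMC immersions of a closed oriented surface of genus two into $S^3$, where the conformal structure and the mean curvature may depend on $s$. Assume for $s=0$ that $\nabla^\lambda$ is irreducible for $\lambda\in\C^*\setminus\{\lambda_1,\lambda_2\}$ and that $\dim\mathcal P_1=\dim\mathcal P_2=2$. Then $f_s$ has spectral degree zero for all small $s$, and so has the half-turn symmetry of Theorem \ref{main}\,$(2)$.

More generally, if irreducibility is replaced by $\dim\mathcal K_\lambda=1$, then the spectral degree is constant near $s=0$.
\end{theorem}

\begin{proof}
By Schur's lemma and Theorem \ref{main}\,(2) it suffices to prove the second statement. The involutions, the Sym points and the operators $D_{\lambda,s}$ depend continuously on $s$. Hence the reduction \eqref{eq-A} at $(\lambda_0,0)$ yields maps $A_s(\lambda)$ which are jointly continuous and holomorphic in $\lambda$. We claim that the lines $\mathcal L_{\lambda,s}$ from the proof of Proposition \ref{prop-poly} are continuous near every point $(\lambda_0,0)$.

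If $\lambda_0$ is not a Sym point, then $\dim\mathcal K_{\lambda_0,0}=1$. For $\lambda_0=0,\infty$ this follows from Lemma \ref{lem-zero} and reality. So $\mathcal L_{\lambda,s}$ is the graph of $G_s(\lambda)$, which is continuous.

Let $\lambda_0=\lambda_j(0)$. As $\dim\mathcal K_{\lambda_j(s),s}=4$ for all $s$, we can write $A_s(\lambda)=(\lambda-\lambda_j(s))B_s(\lambda)$ with $B_s(\lambda)$ jointly continuous. By Lemma \ref{lem-sym} the kernel of $B_0(\lambda_0)$ is one-dimensional. So the nearby kernels have dimension at most one. They contain the lines corresponding to $\mathcal L_{\lambda,s}$, and the claim follows.

By compactness, $\mathcal L_{\cdot,s}$ is for small $s$ a continuous family of line bundles over $\C P^1$. Its degree $-p$ is therefore constant.
\end{proof}

\section{Applications to minimal surfaces in $S^3$}

Minimal surfaces in $S^3$ are Willmore surfaces, and their Willmore energy $W=\int(1+H^2)\,\dd A$ equals their area. So the $2^k$ immersions of Theorem \ref{main}\,(3) have the same conformal type and the same energy. We now show that B\"acklund transforms cannot exist if the first nonzero eigenvalue of the Laplacian is $2$. Yau conjectured that this eigenvalue condition holds for all embedded minimal surfaces. The second half of the proof is the argument of Li--Yau \cite{LY} and Montiel--Ros \cite{MR}.

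\begin{theorem}\label{thm-first}
Let $f:M\to S^3$ be a conformal minimal immersion of any genus $g\geq2$, and assume that the first nonzero eigenvalue of its Laplacian is $2$. Then $\nabla^\lambda$ is irreducible for all $\lambda\in\C^*\setminus S^1$. In particular, $f$ has no B\"acklund transform defined on $M$.
\end{theorem}

\begin{proof}
Otherwise, by \eqref{eq-real}, there is a $\nabla^\alpha$-parallel line bundle $L$ with $0<|\alpha|<1$. Let $\hat f$ be the transform along $L$. It is minimal and has the same area as $f$.

Since $L$ is flat, $\Hom(L,V/S)$ has degree $g-1\neq0$. So the projection $L\to V/S$ vanishes at some point. There $L=S$, and Lemma \ref{lem-dress} gives $\hat\Phi=-\alpha\Phi$. Thus $f$ and $\hat f$ induce different metrics.

By Hersch's lemma \cite{LY} there is a Moebius transformation $T$ of $S^3$ such that $\varphi=T\circ\hat f:M\to\R^4$ has mean zero for the metric of $f$. Using this metric, the eigenvalue assumption and the Moebius invariance of $W$, we get
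\[
\Area(f)\leq\frac12\int_M|\dd\varphi|^2\,\dd A=\Area(\varphi)\leq W(\varphi)=W(\hat f)=\Area(f).
\]
So equality holds throughout. Hence $\varphi$ is minimal and $\Delta\varphi=-2\varphi$. From $|\varphi|=1$ we obtain $|\dd\varphi|^2=2$, so that $\varphi$ and $f$ induce the same metric.

It remains to see that $T$ is an isometry. Its conformal factor is a multiple of $(1-\langle e,x\rangle)^{-1}$ for some $e\in\R^4$. As both $\hat f$ and $\varphi$ are minimal, $\langle e,\hat\nu\rangle=0$ for the unit normal $\hat\nu$ of $\hat f$. Since $g\geq2$, the shape operator of $\hat f$ is invertible outside a finite set. Differentiating, we find that $e$ is also orthogonal to the tangent planes. So $e$ is parallel to $\hat f$ at every point, which forces $e=0$. Thus $f$ and $\hat f$ induce the same metric, a contradiction.
\end{proof}

Choe and Soret \cite{CS} proved that the first nonzero eigenvalue of every Lawson surface $\xi_{m,k}$ is $2$. This gives the following.

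\begin{corollary}
For every Lawson surface $\xi_{m,k}$ with $mk\geq2$, the connections $\nabla^\lambda$ are irreducible for all $\lambda\in\C^*\setminus S^1$.
\end{corollary}

\begin{remark}
By Theorems \ref{main} and \ref{thm-first}, an embedded minimal surface of genus two without the half-turn symmetry would have a closed B\"acklund transform, and would be a counterexample to Yau's conjecture. The second conclusion also follows directly from \cite{MR}. To obtain the symmetry it would suffice to prove the irreducibility statement of Theorem \ref{thm-first} for embedded surfaces of genus two. This remains open.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Bo} A.~I. Bobenko, \emph{All constant mean curvature tori in $\R^3$, $S^3$, $H^3$ in terms of theta-functions}, Math. Ann. 290 (1991), 209--245.
\bibitem{BDLQ} F.~E. Burstall, J.~F. Dorfmeister, K. Leschke, A.~C. Quintino, \emph{Darboux transforms and simple factor dressing of constant mean curvature surfaces}, Manuscripta Math. 140 (2013), 213--236.
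\bibitem{BK} F.~E. Burstall, M. Kilian, \emph{Equivariant harmonic cylinders}, Q. J. Math. 57 (2006), 449--468.
\bibitem{CS} J. Choe, M. Soret, \emph{First eigenvalue of symmetric minimal surfaces in $S^3$}, Indiana Univ. Math. J. 58 (2009), 269--281.
\bibitem{DW} J.~F. Dorfmeister, P. Wang, \emph{Equivariant primitive harmonic maps into $k$-symmetric spaces, with applications to Willmore surfaces}, arXiv preprint, June 2024.
\bibitem{Go} W.~M. Goldman, \emph{Ergodic theory on moduli spaces}, Ann. of Math. 146 (1997), 475--507.
\bibitem{HH} L. Heller, S. Heller, \emph{Free and constrained Willmore minimizers of high genus in the 3-sphere}, arXiv:2612.20883.
\bibitem{HHT} L. Heller, S. Heller, M. Traizet, \emph{Area estimates for high genus Lawson surfaces via DPW}, J. Differential Geom. 124 (2023), 1--35.
\bibitem{He1} S. Heller, \emph{Higher genus minimal surfaces in $S^3$ and stable bundles}, J. Reine Angew. Math. 685 (2013), 105--122.
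\bibitem{He2} S. Heller, \emph{A spectral curve approach to Lawson symmetric CMC surfaces of genus 2}, Math. Ann. 360 (2014), 607--652.
\bibitem{HL} V. Heu, F. Loray, \emph{Flat rank two vector bundles on genus two curves}, Mem. Amer. Math. Soc. 259 (2019).
\bibitem{Hi} N.~J. Hitchin, \emph{Harmonic maps from a 2-torus to the 3-sphere}, J. Differential Geom. 31 (1990), 627--710.
\bibitem{Ka} N.~M. Katz, \emph{Rigid local systems}, Ann. of Math. Stud. 139, Princeton, 1996.
\bibitem{Ku} R. Kusner, \emph{Comparison surfaces for the Willmore problem}, Pacific J. Math. 138 (1989), 317--345.
\bibitem{La} H.~B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970), 335--374.
\bibitem{LY} P. Li, S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. 69 (1982), 269--291.
\bibitem{MN} F.~C. Marques, A. Neves, \emph{Min-max theory and the Willmore conjecture}, Ann. of Math. 179 (2014), 683--782.
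\bibitem{MR} S. Montiel, A. Ros, \emph{Minimal immersions of surfaces by the first eigenfunctions and conformal area}, Invent. Math. 83 (1986), 153--166.
\bibitem{NW} R. Ni, P. Wang, \emph{The Willmore conjecture for 2-tori in the $n$-sphere}, arXiv:2612.14351.
\bibitem{PS} U. Pinkall, I. Sterling, \emph{On the classification of constant mean curvature tori}, Ann. of Math. 130 (1989), 407--451.
\bibitem{TU} C.-L. Terng, K. Uhlenbeck, \emph{B\"acklund transformations and loop group actions}, Comm. Pure Appl. Math. 53 (2000), 1--75.
\end{thebibliography}
\end{document}
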